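\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{pro}{Proposition}[section]
\newtheorem{thm}[pro]{Theorem}
\newtheorem{cor}[pro]{Corollary}
\newtheorem{lem}[pro]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[pro]{Remark}
\newtheorem{dfn}[pro]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\s}{\mathcal{S}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\ep}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\bou}{\mathbf{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\ut}{\tilde u}

\title{The Lipschitz Hauptvermutung in o-minimal structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that two semialgebraic sets which are bi-Lipschitz homeomorphic through a mapping definable in some o-minimal structure are semialgebraically bi-Lipschitz homeomorphic. This holds in every dimension, for the outer, inner, and ambient classifications, and the Lipschitz constants are kept up to an arbitrarily small error. It follows from an approximation theorem with constraints: a definable Lipschitz or bi-Lipschitz mapping whose graph lies in a semialgebraic set can be approximated by semialgebraic mappings having the same properties. The structure need not be polynomially bounded, and the semialgebraic sets may be replaced with any o-minimal substructure.
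\end{abstract}
\maketitle

\section{Introduction}
Singular sets are usually classified by means of tame homeomorphisms, which may be semialgebraic, subanalytic, or definable in a larger o-minimal structure. It is a basic question whether the classification depends on this choice. In topology it does not: this is the subanalytic Hauptvermutung of M.~Shiota and M.~Yokoi \cite{SY}, which Shiota extended to all o-minimal structures \cite{Sh1,Sh2}. These theorems give no control on distances. In Lipschitz geometry, independence of the structure can be read off from explicit classifications in low dimension, such as Birbrair's inner classification of surface germs \cite{Bi}, but we know of no earlier result in arbitrary dimension. Some tameness is certainly needed, since there are bi-Lipschitz equivalent semialgebraic germs that are not definably equivalent \cite{KLPS}.

The question is one of approximation. A.~Fischer \cite{Fi} smoothed definable Lipschitz mappings with an arbitrarily small loss on the constant, and N.~Nguyen, A.~Valette, and G.~Valette \cite{NVV} recently did so for the inner metric. Their approximations stay in the given structure, take values in a Euclidean space or in a manifold, and need not be injective. To compare classifications, one has to pass to a smaller structure, to respect a singular target, and to preserve invertibility.

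We show that all of this is possible. Let $f$ be an outer or inner Lipschitz mapping on a semialgebraic set, definable in any o-minimal structure, and let $Z$ be any semialgebraic set containing its graph. Then $f$ is approximated by semialgebraic mappings with graph in $Z$ and almost the same Lipschitz constant (Theorem \ref{A}). If $f$ is a bi-Lipschitz homeomorphism onto a semialgebraic set then so are the approximations, with almost the same two constants (Theorem \ref{B}). The Lipschitz Hauptvermutung follows: \emph{the outer, inner, and ambient definable bi-Lipschitz classifications of semialgebraic sets and germs are the same in all o-minimal structures} (Corollary \ref{haupt}). Since $Z$ is arbitrary, the same is true of the right equivalence of mappings and of Lipschitz homotopies and isotopies (Corollary \ref{maps}). The proof also gives piecewise linear approximations of definable bi-Lipschitz homeomorphisms of polyhedra, with almost the same constants (Corollary \ref{PL}).

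One cannot ask the difference between $f$ and its approximation to have a small Lipschitz constant, for $f$ may have a crease along $y=e^{-1/x}$. We only ask each value of the derivative of the approximation to be close to the derivative of $f$ at some \emph{other} point (Theorem \ref{models}). The main step is to bring $f$ to the form $G(P(x'),x_n)$, where $G$ is semialgebraic and $P$ is a definable Lipschitz mapping of $n-1$ variables. This relies on G.~Valette's regular systems of hypersurfaces \cite{V1,V2} and on a discrete Legendre transform, whose estimates do not depend on the slopes of these hypersurfaces (Lemma \ref{legendre}).

All norms $|\cdot|$ are Euclidean or operator norms, $\bou(x,r)$ is an open ball, $\pa A:=\overline A\setminus\mathrm{int}\,A$, and $a_+:=\max(a,0)$. We write $\Lip(f)$ for the Lipschitz constant of $f$. Partitions are always finite.

\section{Framework}
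\subsection{O-minimal structures}
We refer to \cite{vdD} for the basic theory. We fix two o-minimal structures $\s\subset\D$ expanding the real field, the main example being the one in which $\s$ consists of the semialgebraic sets. The word \emph{definable} refers to $\D$, and we speak of \emph{$\s$-sets} and \emph{$\s$-mappings} for the objects definable in $\s$. The results of this section hold in every o-minimal structure, and will be used in both.

A subset of $\R^n$ is \emph{thin} if it is definable and has empty interior. A property holds \emph{generically} if it holds outside a thin set. Boundaries of definable sets are thin, and definable mappings are generically $\mathcal C^1$. A generic segment meets a given thin set at finitely many points. Hence, if $u$ is continuous and definable on $\R^n$, and if $N$ is a seminorm such that generically $|d_xu(\cdot)|\le N(\cdot)$, then
\begin{equation}\label{integrate}
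|u(x)-u(y)|\le N(x-y)\qquad\text{for all }x,y.
\end{equation}
We will use the definable Kirszbraun theorem of M.~Aschenbrenner and A.~Fischer.

\begin{thm}[\cite{AF}]\label{kirsz}
A definable $L$-Lipschitz mapping from a subset of $\R^n$ to $\R^k$ has a definable $L$-Lipschitz extension to $\R^n$.
\end{thm}

\subsection{Regular systems of hypersurfaces}
A unit vector $\lambda\in\R^n$ gives coordinates $x=(x',x_n)\in\lambda^\perp\times\R$, where $x=x'+x_n\lambda$. A \emph{$\lambda$-band} is a set
$$B=\{x:\xi_-(x')<x_n<\xi_+(x')\},$$
where $\xi_-\le\xi_+$ are definable Lipschitz functions on $\lambda^\perp$. One of the two may be identically infinite, and is then omitted from the formulas. We set
$$\rho_B(x):=\min\big(x_n-\xi_-(x'),\,\xi_+(x')-x_n\big).$$
This function is positive on $B$ and vanishes on $\pa B$. If $\xi_\pm$ are $K$-Lipschitz then
\begin{equation}\label{ball}
\bou\big(x,\rho_B(x)/(1+K)\big)\subset B\qquad\text{for }x\in B.
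\end{equation}
The next theorem is the existence of regular systems of hypersurfaces; see \cite[Section 3]{V1} and, for arbitrary o-minimal structures, \cite[Section 4]{V2}.

\begin{thm}[G. Valette]\label{system}
Let $W\subset\R^n$ be thin, $n\ge1$. There are closed definable sets $\emptyset=E_0\subset E_1\subset\dots\subset E_b\subset E_{b+1}=\R^n$, $b\ge1$, and unit vectors $\lambda_0,\dots,\lambda_b$, such that $W\subset\bigcup_{j=1}^b\pa E_j$ and, in the coordinates given by $\lambda_j$,
$$E_j=\{x_n\le\xi_j(x')\},\qquad E_{j+1}=\{x_n\le\zeta_j(x')\}.$$
Here $\xi_j\le\zeta_j$ are definable Lipschitz functions on $\lambda_j^\perp$, except that $\xi_0=-\infty$ and $\zeta_b=+\infty$.
\end{thm}

The complement of $\bigcup\pa E_j$ is the disjoint union of the $\lambda_j$-bands $B_j:=\mathrm{int}\,E_{j+1}\setminus E_j$. \emph{We can and will assume that each $B_j$ is connected or empty.} Indeed, if $0<j<b$ and $D_1,\dots,D_r$ are the components of $\{\xi_j<\zeta_j\}$, it suffices to insert the Lipschitz functions $\xi_j+(\zeta_j-\xi_j)\mathbf 1_{D_1\cup\dots\cup D_i}$ in the system. Applying the theorem to the boundaries of the elements of a partition, we get:

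\begin{lem}\label{cells}
Every definable partition of $\R^n$, $n\ge1$, has a definable refinement of which each element is, in suitable orthonormal coordinates, of the form
$$\{z'\in Z',\ z_n=\theta(z')\}\quad\text{or}\quad\{z'\in Z',\ \theta_-(z')<z_n<\theta_+(z')\}.$$
Here $\theta$ and $\theta_\pm$ are definable Lipschitz functions on $\R^{n-1}$, with $\theta_-<\theta_+$ on $Z'$, and one of $\theta_\pm$ may be infinite.
\end{lem}

\subsection{Almost convex sets}
\begin{dfn}
A set $Q$ is \emph{$\eta$-convex} if any two points $p,q\in Q$ are joined by a continuous definable arc $\gamma:[0,1]\to Q$ satisfying generically $|\dot\gamma-(q-p)|\le\eta|q-p|$. A Lipschitz mapping $F$ is \emph{$\eta$-affine} on $Q$ if $F-A$ is $\eta$-Lipschitz on $Q$ for some linear mapping $A$ with $|A|\le\Lip(F)$.
\end{dfn}

In the latter case, for a definable Lipschitz mapping $w$ from an open set to $Q$, we have generically
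\begin{equation}\label{chain}
|d(F\circ w)-A\circ dw|\le\eta|dw|.
\end{equation}
Note also that a $c$-Lipschitz mapping $e$ on $[0,1]$ that vanishes at both ends satisfies
\begin{equation}\label{ends}
|e(s)|\le 2cs(1-s).
\end{equation}
The following lemma is a variant of the quasi-convex decompositions of Kurdyka, Orro, and Parusi\'nski \cite{KO,KP}.

\begin{lem}\label{convex}
Let $F:\R^n\to\R^k$ be definable and Lipschitz, and let $0<\eta<1$. Every definable partition of $\R^n$ has a definable refinement into $\eta$-convex sets on which $F$ is $\eta$-affine.
\end{lem}
\begin{proof}
We argue by induction on $n$, the case $n=0$ being trivial. It is enough to obtain $\eta$-convexity. Indeed, we may first stratify $F$ by $\mathcal C^1$ manifolds $S$, and subdivide these so that $d_x(F_{|S})$, extended by $0$ on $T_xS^\perp$, stays within $\eta/2$ of one of its values $A$. Integration along the arcs of an $\eta$-convex subset then shows that $F-A$ is $\eta$-Lipschitz on it.

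Take a set as in Lemma \ref{cells} and a small $\eta'>0$. By induction we may assume that $Z'$ is $\eta'$-convex, and that the functions $\theta$ or $\theta_\pm$ are $\eta'$-affine on it. Given two points $p,q$ of our set, let $\gamma$ be the arc joining $p'$ to $q'$ in $Z'$. For each of these functions put
$$\bar\theta(s):=(1-s)\theta(p')+s\theta(q'),\qquad e_\theta:=\theta\circ\gamma-\bar\theta .$$
Then $e_\theta$ vanishes at $0$ and $1$, and $|\dot e_\theta|\le C\eta'|p-q|$ by (\ref{chain}), with $C$ independent of $\eta'$. Let $c(s):=(1-s)p_n+sq_n$. If a single finite function $\theta$ is involved, the arc $(\gamma,c+e_\theta)$ is suitable for small $\eta'$.

Otherwise write $c=(1-\mu)\bar\theta_-+\mu\bar\theta_+$, with $0<\mu(s)<1$. Setting $w:=\bar\theta_+-\bar\theta_-$, which is affine and positive, we have
$$|\dot\mu(s)|=\frac{|\mu(1)-\mu(0)|\,w(0)w(1)}{w(s)^2}\le\frac1{4s(1-s)}.$$
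The arc $\big(\gamma,(1-\mu)\,\theta_-\circ\gamma+\mu\,\theta_+\circ\gamma\big)$ joins $p$ to $q$ in our set. Its last component differs from $c$ by $(1-\mu)e_{\theta_-}+\mu e_{\theta_+}$, whose derivative is at most $2C\eta'|p-q|$ in absolute value, by (\ref{ends}). It is thus suitable for small $\eta'$.
\end{proof}

\subsection{The inner metric}
Let $d_X(x,y)\in[0,+\infty]$ be the infimum of the lengths of the continuous arcs joining $x$ to $y$ in $X$. A mapping $f$ on $X$ is \emph{inner $L$-Lipschitz} if $|f(x)-f(y)|\le Ld_X(x,y)$. It then multiplies lengths by at most $L$, so that it is also $L$-Lipschitz for the inner metric of any set containing its image. \emph{Outer} refers to the Euclidean distance. The next lemma is essentially contained in \cite{KO,BM}.

\begin{lem}\label{inner}
Let $X$ be a connected $\s$-set and $0<\eta<1$. There are a finite covering of $X$ by $\s$-sets $X_i$, closed in $X$, and an $\s$-mapping $\iota_X=(\id,\alpha):X\to\R^p$, such that:
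\begin{enumerate}[(i)]
\item $d_X(x,y)\le(1+\eta)|x-y|$ for $x,y\in X_i$;
\item a mapping which is $L$-Lipschitz on each $X_i$ is inner $L$-Lipschitz;
\item $C^{-1}d_X(x,y)\le|\iota_X(x)-\iota_X(y)|\le Cd_X(x,y)$ for some constant $C$.
\end{enumerate}
In particular, $\iota_X$ is Lipschitz on each $X_i$ and is a homeomorphism onto its image.
\end{lem}
\begin{proof}
Let the $X_i$ be the closures in $X$ of the elements of a partition into $\eta$-convex $\s$-sets. Then $(i)$ holds, as a limit point can be reached by concatenating arcs with summable lengths.

Call \emph{chain} a finite sequence in which any two consecutive points lie in a common $X_i$. Every arc passes in order through the points of a chain joining its ends. To see this, pass from a point of the arc to the last point of the arc in some $X_i$ which contains both this point and later ones; no index is used twice. This gives $(ii)$.

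Let $\tilde d(x,y)$ be the infimum of the lengths of the chains from $x$ to $y$. This is a metric satisfying $|x-y|\le\tilde d\le d_X\le(1+\eta)\tilde d$. It is an $\s$-function, since a chain that uses some $X_i$ twice can be shortened. Set $\alpha_i:=\tilde d(\cdot,X_i)$. The upper bound of $(iii)$ is clear. For $x,z\in X_i$ we have $\tilde d(x,y)\le|x-y|+2\tilde d(z,y)$. Hence $\tilde d(x,y)\le|x-y|+2|\alpha_i(y)-\alpha_i(x)|$, which is the lower bound.
\end{proof}

\section{Prepared mappings}
\begin{dfn}
A mapping on $\R^n$ is \emph{$\lambda$-prepared} if, in the coordinates given by $\lambda$, it can be written
$$x\mapsto G(P(x'),x_n),$$
where $P:\lambda^\perp\to\R^m$ is definable and Lipschitz, and $G$ is a Lipschitz $\s$-mapping on $\R^{m+1}$.
\end{dfn}

Linear mappings are $\lambda$-prepared, and so is $\rho_B$ for every $\lambda$-band $B$. The class is stable under forming tuples and under composition on the left with Lipschitz $\s$-mappings, such as sums, maxima, and minima.

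The point of the next lemma is that the constant $4$ does not depend on the band.

\begin{lem}\label{legendre}
Let $B$ be a $\lambda$-band, $e:B\to\R$ a definable $1$-Lipschitz function, and $\delta>0$. There is a $4$-Lipschitz $\lambda$-prepared function $\tilde e$ such that $|\tilde e-e|\le\delta\rho_B$ on $B$.
\end{lem}
\begin{proof}
Extend $e$ to a definable $1$-Lipschitz function on $\R^n$. Let the functions $\xi_\pm$ defining $B$ be $K$-Lipschitz. Choose $\eta$ such that $1/\eta$ is an integer, $2\eta\le\delta$, and $2\eta K\le1$.

Partition the graph of $e_{|B}$ into $\frac\eta4$-convex sets. Their projections $Q$ partition $B$. By (\ref{ends}), and since $(x,y)\mapsto e(x)-y$ is $\sqrt2$-Lipschitz, we have for $p,q\in Q$ and $s\in[0,1]$
\begin{equation}\label{almost}
e((1-s)p+sq)\le(1-s)e(p)+se(q)+\eta s(1-s)|p-q|.
\end{equation}
For $c\in\eta\mathbb Z\cap[-1,1]$ and $x'\in\lambda^\perp$, set
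$$\varphi_{Q,c}(x'):=\inf_{p\in Q}\big(e(p)-cp_n+3|p'-x'|\big).$$
This function is either identically $-\infty$, in which case we discard it, or definable and $3$-Lipschitz. We claim that
$$\tilde e(x):=\min_Q\,\max_c\,\big(cx_n+\varphi_{Q,c}(x')\big)$$
is suitable. Taking for $Q$ the piece that contains $x$, and $p=x$, we see that $\tilde e\le e$ on $B$. It remains to find, for each $x\in B$ and each $Q$, a slope $c$ such that
\begin{equation}\label{goal}
cx_n+\varphi_{Q,c}(x')\ge e(x)-2\eta\rho_B(x).
\end{equation}
This will also show that some $c$ is retained for each $Q$, so that $\tilde e$ is prepared and $\sqrt{10}$-Lipschitz.

Replacing $\lambda$ with $-\lambda$ if necessary, we may assume $\rho_B(x)=x_n-\xi_-(x')$. For $p\in Q$ put
$$\beta(p):=e(p)-e(x)+2|p'-x'|+\eta(x_n-p_n)_+,$$
and note that $\beta(p)\ge-|p_n-x_n|$. Let $p,q\in Q$ satisfy $p_n<x_n<q_n$, and choose $s$ such that $z:=(1-s)p+sq$ has $z_n=x_n$. With $r:=(1-s)|p'-x'|+s|q'-x'|$ we have
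$$|z-x|\le r\qquad\text{and}\qquad s(1-s)|p-q|\le r+(1-s)(x_n-p_n).$$
Since $e(x)\le e(z)+r$, (\ref{almost}) yields $(1-s)\beta(p)+s\beta(q)\ge0$, that is,
$$\frac{\beta(p)}{p_n-x_n}\le\frac{\beta(q)}{q_n-x_n}.$$
Quotients as on the left are at most $1$, and quotients as on the right are at least $-1$. Some $c_0\in[-1,1]$ therefore separates the two families, which means that $\beta(p)\ge c_0(p_n-x_n)$ for all $p\in Q$.

Take $c\in\eta\mathbb Z\cap[-1,1]$ with $c_0-\eta<c\le c_0$. Then, for $p\in Q$,
$$e(p)-e(x)+2|p'-x'|+2\eta(x_n-p_n)_+\ge c(p_n-x_n).$$
Since $p_n>\xi_-(p')$, we have $(x_n-p_n)_+\le\rho_B(x)+K|p'-x'|$. As $2\eta K\le1$, (\ref{goal}) follows.
\end{proof}

We now take constraints into account. Given a partition $\Z$ of $\R^k$, we write $z\sim w$ when $z$ and $w$ belong to the same element.

\begin{pro}\label{prep}
Let $u:\R^n\to\R^k$ be definable and Lipschitz, $\Z$ a partition of $\R^k$ into $\s$-sets, and $\ep>0$. There is a thin set $W$ with the following property. For every $\lambda$, every connected $\lambda$-band $B$ disjoint from $W$, and every $\delta>0$, there is a $\lambda$-prepared mapping $\ut$ such that on $B$:
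\begin{enumerate}[(i)]
\item $\ut(x)\sim u(x)$;
\item $|\ut-u|\le\delta\rho_B$;
\item $|d\ut-du|\le\ep$ generically.
\end{enumerate}
\end{pro}
\begin{proof}
We argue by induction on $k$, the case $k=0$ being trivial. We may assume the elements of $\Z$ to be as in Lemma \ref{cells}, applied in $\s$. We include in $W$ the boundaries of the sets $u^{-1}(Z)$, $Z\in\Z$, so that $u(B)$ will lie in a single $Z$. It is thus enough to fix $Z$, and to construct a thin set which is suitable for the bands satisfying $u(B)\subset Z$.

Write $u=(u',u_k)$ in the coordinates adapted to $Z$. Let $M\ge1$ bound the Lipschitz constants of $u$ and of $\theta$ or $(\theta_-,\theta_+)$, and take $\eta<\min(1,\ep/9M)$. By Lemma \ref{convex}, there is a partition of $\R^{k-1}$ into $\s$-sets, compatible with $Z'$, on whose elements these functions are $\eta$-affine. We include in $W$ the thin set given by the induction hypothesis for $u'$, this partition, and $\eta$. If $Z$ is of the second type, set
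$$a_-:=u_k-\theta_-\circ u',\qquad a_+:=\theta_+\circ u'-u_k,$$
and also include in $W$ the boundaries of the elements of a partition of $\R^n$ on which $u_k$, $a_-$, and $a_+$ are $\eta$-affine. These three functions will then be $\eta$-affine on $B$.

Let now $B$ and $\delta$ be given, the functions defining $B$ being $K$-Lipschitz. Write $\rho=\rho_B$, and choose $\delta'>0$ such that
$$(M+2)\delta'\le\delta,\qquad 2(M+1)(1+K)\delta'\le\eta.$$
The induction hypothesis, applied with $\delta'$, gives a prepared mapping $\ut'$, and $\ut'(B)\subset Z'$. Near a generic point of $B$, both $u'$ and $\ut'$ take values in one and the same set on which $\theta$ is $\eta$-affine. By (\ref{chain}) we therefore have on $B$
\begin{equation}\label{theta}
|\theta\circ\ut'-\theta\circ u'|\le M\delta'\rho,\qquad|d(\theta\circ\ut')-d(\theta\circ u')|\le4M\eta,
\end{equation}
the second inequality holding generically. The same goes for $\theta_\pm$. If $Z$ is a graph, $\ut:=(\ut',\theta\circ\ut')$ is suitable.

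Assume that $Z$ is of the second type. Let $\ell$ be a linear form such that $u_k-\ell$ is $\eta$-Lipschitz on $B$. Lemma \ref{legendre}, applied to $(u_k-\ell)/\eta$, provides a prepared function $\hat u$ satisfying on $B$
$$|\hat u-u_k|\le\delta'\rho,\qquad|d\hat u-du_k|\le5\eta\ \text{ generically}.$$
Set $m:=\kappa\min(\rho,\theta_+\circ\ut'-\theta_-\circ\ut')$, where $0<\kappa<\min(\delta',\frac13)$ is so small that $\Lip(m)\le\eta$, and define
$$\ut_k:=\max\big(\theta_-\circ\ut'+m,\ \min(\hat u,\ \theta_+\circ\ut'-m)\big).$$
The mapping $\ut:=(\ut',\ut_k)$ is prepared. As $m>0$ on $B$, it sends $B$ into $Z$, which is $(i)$. On $B$ we have $u_k=\max(\theta_-\circ u',\min(u_k,\theta_+\circ u'))$. Comparing the two formulas gives $|\ut_k-u_k|\le(M+1)\delta'\rho$, whence $(ii)$.

Near a generic point $x\in B$, the function $\ut_k$ coincides with one of the three functions that occur in its definition. If this is $\hat u$ then $|d\ut_k-du_k|\le5\eta$. Suppose that it is $\theta_-\circ\ut'+m$, the remaining case being symmetric. Then, near $x$,
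\begin{equation}\label{active}
\ut_k-u_k=(\theta_-\circ\ut'-\theta_-\circ u')+m-a_-,
\end{equation}
so that $a_-(x)\le2(M+1)\delta'\rho(x)\le\eta\rho(x)/(1+K)$. Let $\ell_-$ be a linear form such that $a_--\ell_-$ is $\eta$-Lipschitz on $B$. Since $a_-$ is positive on the ball (\ref{ball}), we have
$$(|\ell_-|-\eta)\frac{\rho(x)}{1+K}\le a_-(x).$$
Hence $|\ell_-|\le2\eta$ and $|d_xa_-|\le3\eta$. By (\ref{theta}) and (\ref{active}), $|d_x\ut_k-d_xu_k|\le(4M+4)\eta$. In all cases $|d\ut-du|\le9M\eta\le\ep$.
\end{proof}

\section{Models of Lipschitz mappings}
\begin{dfn}
Let $u,v:\R^n\to\R^k$ be definable and Lipschitz, and let $\Z$ be a partition of $\R^k$ into $\s$-sets. We say that $v$ is an \emph{$\ep$-model} of $u$ for $\Z$ if:
\begin{enumerate}[(a)]
\item for every $y$ there is $x$ such that $u(x)\sim v(y)$;
\item for generic $y$, the set of points $x$ at which $u$ is differentiable, $u(x)\sim v(y)$, and $|d_xu-d_yv|<\ep$, is not thin.
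\end{enumerate}
\end{dfn}

This notion behaves well under changes of variables.

\begin{lem}\label{invert}
Let $h$ be a definable bi-Lipschitz homeomorphism of $\R^n$, $n\ge1$.
\begin{enumerate}[(i)]
\item There is a semilinear set $Z_h\subset\R^{2n}$ such that, for small $\eta$, if $(\sigma,h^*)$ is an $\eta$-model of $(\id,h)$ for a partition compatible with $Z_h$, then $\sigma$ and $h^*$ are bi-Lipschitz homeomorphisms of $\R^n$.
\item Let $(h^*,w^*)$ be an $\eta$-model of $(h,w)$ for the partition $\{\R^n\times Z:Z\in\Z\}$, where $h^*$ is a bi-Lipschitz homeomorphism. For small $\eta$, the mapping $w^*\circ(h^*)^{-1}$ is a $C\eta$-model of $w\circ h^{-1}$ for $\Z$, where $C$ only depends on $h$ and $w$.
\end{enumerate}
\end{lem}
\begin{proof}
Assertion $(ii)$ follows from the chain rule, because $h$ and $h^*$ preserve thin sets and $(dh)^{-1}$ is bounded.

For $(i)$, let $\|\cdot\|$ be the maximum norm. Choose $c,R>0$ such that $\|h(x)\|\ge c\|x\|$ when $\|x\|\ge R$. Choose a piecewise linear mapping $q$ such that $\|q-h\|<cR/2$ on $\{\|x\|=R\}$. Let $Z_h$ be the set of pairs $(x,y)$ satisfying
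$$\|x\|\ge R\Rightarrow\|y\|\ge c\|x\|\qquad\text{and}\qquad\|x\|=R\Rightarrow\|y-q(x)\|<cR/2.$$
It contains the graph of $h$. By (\ref{integrate}), $\sigma-\id$ is $\eta$-Lipschitz, so that $\sigma$ is a bi-Lipschitz homeomorphism. The graph of $g:=h^*\circ\sigma^{-1}$ lies in $Z_h$, by (a). Hence $g$ is proper, and it has the same degree $\pm1$ as $h$, since $\|g-h\|<\|h\|$ on $\{\|x\|=R\}$ and neither mapping vanishes outside this cube.

The sign of $\det dh$ is everywhere equal to this degree, and $dg$ is generically within $C\eta$ of a value of $dh$. For small $\eta$, the determinant of $dg$ thus generically has the same sign, and $(dg)^{-1}$ is generically bounded. The image of a thin set being thin, the degree formula shows that a generic point has exactly one preimage under $g$.

Moreover $g$ is open. For $n=1$ it is strictly monotone. For $n\ge2$ it is, up to a reflection, a nonconstant mapping of bounded distortion, and such mappings are open by Reshetnyak's theorem \cite[Theorem I.4.1]{Ri}. An open mapping whose generic fibers are single points is injective. Thus $g$ is a homeomorphism of $\R^n$, and $g^{-1}$ is Lipschitz by (\ref{integrate}).
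\end{proof}

\begin{thm}\label{models}
For every definable Lipschitz mapping $u:\R^n\to\R^k$, every partition $\Z$ of $\R^k$ into $\s$-sets, and every $\ep>0$, some $\s$-mapping is an $\ep$-model of $u$ for $\Z$.
\end{thm}
\begin{proof}
We argue by induction on $n$, for all $k$ at once. For $n=0$, take $u$ itself. Let $n\ge1$, and let $e_n$ be the last vector of the canonical basis.

\medskip\noindent{\bf Step 1.} \emph{The theorem holds if $u$ is $e_n$-prepared.}

Write $u(x)=G(P(x'),x_n)$, with $P:\R^{n-1}\to\R^m$, and let $\eta>0$ be small. By Lemma \ref{convex}, there is a cell decomposition of $\R^{m+1}$ in $\s$ such that, on each cell, $G$ is $\eta$-affine and takes values in a single element of $\Z$. It induces a cell decomposition of $\R^m$. By induction, $P$ has an $\eta$-model $P^*$ for the latter which is an $\s$-mapping. Set
$$v(y):=G(P^*(y'),y_n).$$
This is a Lipschitz $\s$-mapping. Given $y$, let $\Gamma$ be the cell containing $(P^*(y'),y_n)$, and let $\Gamma'$ be its projection. There is $x'$ with $P(x')\in\Gamma'$, and then $x_n$ with $(P(x'),x_n)\in\Gamma$. This proves (a).

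If $y$ is generic then $P^*\times\id$ maps a neighborhood of $y$ into $\Gamma$. This cell is therefore not a graph, but the region between two continuous (or infinite) functions on $\Gamma'$. There is also a nonempty open set $U'$ on which $P(x')\in\Gamma'$ and $|d_{x'}P-d_{y'}P^*|<\eta$. The set
$$U:=\{x:x'\in U',\ (P(x'),x_n)\in\Gamma\}$$
is open and nonempty, and $u(x)\sim v(y)$ on it. Apply (\ref{chain}) on $\Gamma$ to both $P\times\id$ and $P^*\times\id$. We get, for generic $x\in U$,
$$|d_xu-d_yv|\le\big(\Lip(G)+2\Lip(P)+3\big)\eta,$$
which proves (b) if $\eta$ is small.

\medskip\noindent{\bf Step 2.} \emph{There are a definable Lipschitz mapping $\ut$ and a definable bi-Lipschitz homeomorphism $h$ of $\R^n$ such that $\ut\sim u$ everywhere, $|d\ut-du|\le\ep/2$ generically, and both $h$ and $\ut\circ h$ are $e_n$-prepared.}

Let $W$ be given by Proposition \ref{prep} for $\ep/2$, and apply Theorem \ref{system} to $W$. For each of the connected bands $B_j$, the proposition (with $\delta=1$) gives a $\lambda_j$-prepared mapping $\ut_j$; if $B_j$ is empty we take $\ut_j=0$. Define $\ut:=\ut_j$ on $B_j$, and $\ut:=u$ on $\bigcup\pa E_j$. Since $\rho_{B_j}$ vanishes on $\pa B_j$, we have $\ut=\ut_j$ on $\overline{B_j}$.

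We construct $h$ as in \cite{V1}. Let $\phi_1:\R^{n-1}\to\pa E_1$ be a definable bi-Lipschitz homeomorphism, and let $\tau_1:=0$. For $1\le j<b$, set
$$\phi_{j+1}:=\phi_j+l_j\lambda_j,\qquad\tau_{j+1}:=\tau_j+l_j,$$
where $l_j:\R^{n-1}\to[0,\infty)$ is determined by the condition $\phi_{j+1}(x')\in\pa E_{j+1}$. Both $\pa E_j$ and $\pa E_{j+1}$ are Lipschitz graphs for $\lambda_j$. Hence $l_j$ is Lipschitz, and $\phi_{j+1}$ is a bi-Lipschitz homeomorphism onto $\pa E_{j+1}$. Put $\tau_0:=-\infty$, $\tau_{b+1}:=+\infty$, and
$$h_0(x):=\phi_1(x')+x_n\lambda_0,\qquad h_j(x):=\phi_j(x')+(x_n-\tau_j(x'))\lambda_j\quad(1\le j\le b).$$
Each $h_j$ is a bi-Lipschitz homeomorphism of $\R^n$ that maps $\{\tau_j<x_n\le\tau_{j+1}\}$ onto $E_{j+1}\setminus E_j$. The restrictions of the $h_j$ to the closed sets $\{\tau_j\le x_n\le\tau_{j+1}\}$ glue together into a bijection $h$ of $\R^n$. Both $h$ and $h^{-1}$ are Lipschitz on the members of a finite closed covering of $\R^n$, and hence are Lipschitz.

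The projection of $h_j(x)$ onto $\lambda_j^\perp$ only depends on $x'$, and $\langle h_j(x),\lambda_j\rangle-x_n$ is a Lipschitz function of $x'$. Consequently $w_j:=(h_j,\ut_j\circ h_j)$ is $e_n$-prepared. It agrees with $w:=(h,\ut\circ h)$ on each segment $\{x'\}\times[\tau_j(x'),\tau_{j+1}(x')]$ which is not reduced to a point. With $c_j:=\max(\tau_j,\min(x_n,\tau_{j+1}))$, we thus have
$$w(x)=w_0(x',c_0)+\sum_{j=1}^b\big(w_j(x',c_j)-w_j(x',\tau_j)\big).$$
This shows that $w$ is $e_n$-prepared. In particular $\ut$ is Lipschitz, which completes Step 2.

\medskip\noindent{\bf Step 3.} Apply Step 1 to $(\id,h,\ut\circ h)$, with a partition compatible with $Z_h\times\R^k$ and with the sets $\R^{2n}\times Z$, $Z\in\Z$. We get an $\eta$-model $(\sigma,h^*,w^*)$ which is an $\s$-mapping, $\eta$ being as small as we wish. By Lemma \ref{invert}, $h^*$ is a bi-Lipschitz homeomorphism and $w^*\circ(h^*)^{-1}$ is an $\frac\ep2$-model of $\ut$. It is therefore an $\ep$-model of $u$.
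\end{proof}

We will use the theorem in the following form.

\begin{cor}\label{graphs}
Let $H$ be a definable bi-Lipschitz homeomorphism of $\R^N$, and let $\Phi,\Psi$ be definable Lipschitz mappings on $\R^N$. Let $T$ be an $\s$-set containing the graph of $(H,\Phi,\Psi\circ H)$, and let $\mu>0$. There are Lipschitz $\s$-mappings $H^*,\Phi^*,\Psi^*$ such that:
\begin{enumerate}[(i)]
\item $H^*$ is a bi-Lipschitz homeomorphism of $\R^N$;
\item the graph of $(H^*,\Phi^*,\Psi^*\circ H^*)$ lies in $T$;
\item $d\Phi^*$ (resp. $d\Psi^*$) is generically within $\mu$ of a value of $d\Phi$ (resp. $d\Psi$).
\end{enumerate}
\end{cor}
\begin{proof}
Theorem \ref{models} gives an $\eta$-model $(\sigma,h^*,\varphi,\psi)$ of $(\id,H,\Phi,\Psi\circ H)$, for a partition compatible with $T$ and with the preimage of $Z_H$. For small $\eta$, Lemma \ref{invert} shows that $H^*:=h^*\circ\sigma^{-1}$, $\Phi^*:=\varphi\circ\sigma^{-1}$, and $\Psi^*:=\psi\circ(h^*)^{-1}$ are suitable.
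\end{proof}

\section{Approximations and the Hauptvermutung}
In the next two theorems, ``Lipschitz'' may be read throughout either as ``outer Lipschitz'' or as ``inner Lipschitz''. None of the sets is assumed to be closed or bounded.

\begin{thm}\label{A}
Let $X\subset\R^n$ and $Z\subset\R^n\times\R^k$ be $\s$-sets, and let $f:X\to\R^k$ be a definable $L$-Lipschitz mapping whose graph lies in $Z$. For every $\ep>0$, there is an $(L+\ep)$-Lipschitz $\s$-mapping $g:X\to\R^k$ such that:
\begin{enumerate}[(i)]
\item the graph of $g$ lies in $Z$;
\item $|f-g|<\ep$ on $X\cap\bou(0,1/\ep)$.
\end{enumerate}
\end{thm}

\begin{thm}\label{B}
Assume in addition that $f$ is a bijection onto an $\s$-set $Y$, and that $f^{-1}$ is $L'$-Lipschitz. Then $g$ can be chosen to be a bijection onto $Y$ whose inverse is $(L'+\ep)$-Lipschitz.

The same holds for germs of bi-Lipschitz homeomorphisms $f:(X,x_0)\to(Y,y_0)$, with $g(x_0)=y_0$.
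\end{thm}

\begin{proof}
We begin with reductions common to both theorems. Let $\eta>0$ be small. In the inner case we may treat each connected component separately, so we assume $X$ to be connected and take $X_i$ and $\iota_X:X\to\R^p$ as in Lemma \ref{inner}. In the outer case we take $X_1:=X$ and $\iota_X:=\id$. In both cases, $f_{|X_i}$ has a definable $(1+\eta)L$-Lipschitz extension $f_i:\R^n\to\R^k$, by Theorem \ref{kirsz}.

Cutting the $X_i$ with a fine grid, we can partition $X\cap[-1/\ep,1/\ep]^n$ into $\s$-sets, each of which is mapped by $f$ into a cube of diameter less than $\ep$. We shrink $Z$ by requiring that, over each of these sets, the second coordinate belong to the corresponding cube. Condition $(ii)$ then follows from $(i)$.

\medskip\noindent\emph{Proof of Theorem \ref{A}.} Let $\pi$ be the projection onto the first $n$ coordinates, and set $\Phi_i:=f_i\circ\pi$ on $\R^p$. For each $x\in X$, the values $\Phi_i(\iota_X(x))$, for the indices such that $x\in X_i$, are all equal to a single point $y$, and $(x,y)\in Z$. This says that the graph of $\Phi=(\Phi_i)_i$ lies in a certain $\s$-set. Corollary \ref{graphs}, with $H=\id$ and $\Psi=0$, gives an $\s$-mapping $\Phi^*$ with the same property. The formulas
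\begin{equation}\label{defg}
g:=\Phi_i^*\circ\iota_X\quad\text{on }X_i
\end{equation}
thus define an $\s$-mapping with graph in $Z$. By $(iii)$ of the corollary and (\ref{integrate}),
\begin{equation}\label{lipg}
|\Phi_i^*(z)-\Phi_i^*(w)|\le(1+\eta)L\,|\pi(z-w)|+\mu|z-w|.
\end{equation}
Now $\pi\circ\iota_X=\id$, and $\iota_X$ is Lipschitz on $X_i$. Choosing first $\eta$ and then $\mu$ small enough, we see that $g$ is $(L+\ep)$-Lipschitz on each $X_i$. In the inner case, we conclude by Lemma \ref{inner}$(ii)$.

\medskip\noindent\emph{Proof of Theorem \ref{B}.} Define in the same way $Y_j$, $\iota_Y:Y\to\R^q$, and $(1+\eta)L'$-Lipschitz extensions $\check f_j$ of the restrictions of $f^{-1}$ to the $Y_j$. Let $\hat X:=\iota_X(X)$ and $\hat Y:=\iota_Y(Y)$. The bijection $\hat f:=\iota_Y\circ f\circ\iota_X^{-1}:\hat X\to\hat Y$ is outer bi-Lipschitz. Extend $\hat f$ and $\hat f^{-1}$ to definable Lipschitz mappings $F:\R^p\to\R^q$ and $\check F:\R^q\to\R^p$. Following a classical device of V.~Klee \cite{Kl}, set
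$$H(a,b):=\big(a-\check F(b+F(a)),\ b+F(a)\big),\qquad(a,b)\in\R^p\times\R^q.$$
Being the composite of two shears, $H$ is a bi-Lipschitz homeomorphism, and $H(a,0)=(0,\hat f(a))$ for $a\in\hat X$.

Let $\Phi_i(a,b):=f_i(\pi(a))$ and $\Psi_j(a,b):=\check f_j(\pi'(b))$, where $\pi'$ is the projection onto the first $k$ coordinates. For all $z\in\R^{p+q}$ we have:
\begin{enumerate}[(1)]
\item $z\in\hat X\times\{0\}$ if and only if $H(z)\in\{0\}\times\hat Y$;
\item if $z=(\iota_X(x),0)$ and $H(z)=(0,\iota_Y(y))$, then $(x,y)\in Z$; moreover $\Phi_i(z)=y$ whenever $x\in X_i$, and $\Psi_j(H(z))=x$ whenever $y\in Y_j$.
\end{enumerate}
These conditions say that the graph of $(H,\Phi,\Psi\circ H)$ lies in an $\s$-set. By Corollary \ref{graphs}, they are satisfied by $\s$-mappings $H^*,\Phi^*,\Psi^*$. Since $H^*$ is bijective, (1) shows that the equation
$$H^*(\iota_X(x),0)=(0,\iota_Y(g(x)))$$
defines an $\s$-bijection $g:X\to Y$. By (2), its graph lies in $Z$, we have $g=\Phi^*_i(\iota_X(\cdot),0)$ on $X_i$, and $g^{-1}=\Psi_j^*(0,\iota_Y(\cdot))$ on $Y_j$. The bound for $g$ is obtained as in (\ref{defg}) and (\ref{lipg}), and the one for $g^{-1}$ in the same way from $\Psi^*$.

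In the case of germs, we take the extensions from small neighborhoods of the base points. Conditions (1) and (2) then hold for $z$ in a small cube centered at $z_0:=(\iota_X(x_0),0)$. We impose them only on this cube, together with $H(z_0)=(0,\iota_Y(y_0))$. As $H^*$ is a homeomorphism, $g$ is a germ of homeomorphism. The estimates are unchanged, because almost shortest arcs between points close to a base point stay close to it.
\end{proof}

\subsection{Independence of the structure}
Two subsets of $\R^n$ are \emph{ambient} bi-Lipschitz equivalent if a bi-Lipschitz homeomorphism of $\R^n$ maps one onto the other.

\begin{cor}[Lipschitz Hauptvermutung]\label{haupt}
If two $\s$-sets, or two germs of $\s$-sets, are outer (resp. inner, ambient) bi-Lipschitz equivalent through a definable homeomorphism, then they are so through an $\s$-homeomorphism. In particular, semialgebraic sets that are bi-Lipschitz equivalent in some o-minimal structure are semialgebraically bi-Lipschitz equivalent.
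\end{cor}
\begin{proof}
The outer and inner cases are contained in Theorem \ref{B}. For the ambient equivalence of $A$ and $A'$, apply it with $X=Y=\R^n$ and $Z=\{(x,y):x\in A\Leftrightarrow y\in A'\}$.
\end{proof}

\begin{cor}\label{maps}
Let $X$ and $Y$ be $\s$-sets, or germs of $\s$-sets in $(i)$.
\begin{enumerate}[(i)]
\item Let $\varphi:X\to\R^m$ and $\psi:Y\to\R^m$ be $\s$-mappings. If $\varphi=\psi\circ f$ for a definable bi-Lipschitz homeomorphism $f:X\to Y$, then $\varphi=\psi\circ g$ for a bi-Lipschitz $\s$-homeomorphism $g$.
\item If an $\s$-mapping on a subset of $X$ extends to a definable Lipschitz mapping (resp. bi-Lipschitz homeomorphism) $X\to Y$, then it extends to one which is an $\s$-mapping, with almost the same constants.
\item Two $\s$-mappings $X\to Y$ that are joined by a definable Lipschitz homotopy (resp. isotopy) are joined by one which is an $\s$-mapping.
\end{enumerate}
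\end{cor}
Here a Lipschitz isotopy is a level preserving bi-Lipschitz homeomorphism $X\times[0,1]\to Y\times[0,1]$.
\begin{proof}
For $(i)$, take $Z=\{(x,y):\varphi(x)=\psi(y)\}$. For $(ii)$, let $Z\subset X\times Y$ be the set which coincides with the graph of the given mapping over its domain, and with $X\times Y$ elsewhere. For $(iii)$, apply this to $X\times\{0,1\}\subset X\times[0,1]$, adding in the case of isotopies the condition that levels be preserved.
\end{proof}

Assertion $(i)$ covers the bi-Lipschitz right equivalence of polynomial germs, as well as the bi-Lipschitz triviality of a semialgebraic mapping.

\subsection{Piecewise linear approximation}
A set is \emph{semilinear} if it is a finite Boolean combination of affine half-spaces. Compact polyhedra and $\R^n$ are examples. A continuous mapping with semilinear graph is piecewise linear, with finitely many pieces.

\begin{cor}\label{PL}
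For the outer metric, Theorems \ref{A} and \ref{B} remain true when $\s$ is the class of semilinear sets. In particular, a definable $L$-bi-Lipschitz homeomorphism between compact polyhedra is a uniform limit of piecewise linear $(L+\ep)$-bi-Lipschitz homeomorphisms, for every $\ep>0$.
\end{cor}
\begin{proof}
In the outer case, we only used the following properties of $\s$. It contains the semilinear sets, it is stable under Boolean operations, products, and projections, it has cell decompositions, and Lemmas \ref{cells} and \ref{convex} hold in it. All of these are true of semilinear sets, which have cell decompositions into convex cells defined by affine functions.
\end{proof}

\begin{rem}
The statements are sharp in three respects.
\begin{enumerate}[(1)]
\item The loss $\ep$ on the constant cannot be removed. The only $1$-Lipschitz mapping from $[0,\pi]$ to a unit half circle that sends the endpoints to its two ends is the parametrization by arc length, which is not semialgebraic.
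\item The approximation cannot be uniform on unbounded sets, since no semialgebraic function on $[1,\infty)$ stays at bounded distance from the logarithm.
\item The definability of $f$ cannot be dropped from Theorem \ref{B}, by the examples of \cite{KLPS} mentioned in the introduction.
\end{enumerate}
\end{rem}

\begin{thebibliography}{99}
\bibitem{AF} M. Aschenbrenner and A. Fischer, \emph{Definable versions of theorems by Kirszbraun and Helly}, Proc. Lond. Math. Soc. 102 (2011), 468--502.
\bibitem{Bi} L. Birbrair, \emph{Local bi-Lipschitz classification of 2-dimensional semialgebraic sets}, Houston J. Math. 25 (1999), 453--472.
\bibitem{BM} L. Birbrair and T. Mostowski, \emph{Normal embeddings of semialgebraic sets}, Michigan Math. J. 47 (2000), 125--132.
\bibitem{vdD} L. van den Dries, \emph{Tame topology and o-minimal structures}, Cambridge University Press, 1998.
\bibitem{Fi} A. Fischer, \emph{Definable smoothing of Lipschitz continuous functions}, Illinois J. Math. 52 (2008), 583--590.
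\bibitem{Kl} V. Klee, \emph{Some topological properties of convex sets}, Trans. Amer. Math. Soc. 78 (1955), 30--45.
\bibitem{KLPS} S. Koike, T. L. Loi, L. Paunescu, and M. Shiota, \emph{Directional properties of sets definable in o-minimal structures}, Ann. Inst. Fourier 63 (2013), 2017--2047.
\bibitem{KO} K. Kurdyka and P. Orro, \emph{Distance g\'eod\'esique sur un sous-analytique}, Rev. Mat. Univ. Complut. Madrid 10 (1997), 173--182.
\bibitem{KP} K. Kurdyka and A. Parusi\'nski, \emph{Quasi-convex decomposition in o-minimal structures. Application to the gradient conjecture}, Adv. Stud. Pure Math. 43 (2006), 137--177.
\bibitem{NVV} N. Nguyen, A. Valette, and G. Valette, \emph{Inner Lipschitz approximation in o-minimal structures}, arXiv:2603.06443.
\bibitem{Ri} S. Rickman, \emph{Quasiregular mappings}, Springer, 1993.
\bibitem{Sh1} M. Shiota, \emph{O-minimal Hauptvermutung for polyhedra I}, Invent. Math. 196 (2014), 163--232.
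\bibitem{Sh2} M. Shiota, \emph{O-minimal Hauptvermutung for polyhedra II}, arXiv:1310.5489.
\bibitem{SY} M. Shiota and M. Yokoi, \emph{Triangulations of subanalytic sets and locally subanalytic manifolds}, Trans. Amer. Math. Soc. 286 (1984), 727--750.
\bibitem{V1} G. Valette, \emph{Lipschitz triangulations}, Illinois J. Math. 49 (2005), 953--979.
\bibitem{V2} G. Valette, \emph{Regular vectors and bi-Lipschitz trivial stratifications in o-minimal structures}, in: Handbook of Geometry and Topology of Singularities IV, Springer, 2023; arXiv:2110.05759.
\end{thebibliography}

\end{document}
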